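\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\title[A barrier for semidefinite approximations of the stability number]{A barrier for semidefinite approximations of the stability number of infinite graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eu}{\mathrm{e}}
\DeclareMathOperator{\las}{las}
\DeclareMathOperator{\cop}{cop}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\begin{abstract}
The stability number of a compact topological packing graph is the value of a copositive program, and it can be approximated by hierarchies of semidefinite programs. We show that in high dimensions the Lasserre hierarchy and the copositive hierarchy exceed the volume bound by an exponential factor, even at exponentially high levels. For the kissing number, every level up to $2^{0.001n}$ has value at least $2^{0.21n}$, whereas the best known configurations have $2^{(0.2075\ldots+o(1))n}$ points. We prove corresponding results for spherical codes, sphere packings and binary codes. The main tool is an explicit feasible solution for locally sparse graphs. It also shows that on the random graph $G(N,d/N)$ the Lasserre hierarchy stays within a constant factor of the theta number up to a level of order $N/d^7$.
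\end{abstract}

\maketitle

\section{Introduction}

Many packing problems ask for the \emph{stability number} $\alpha(G)$ of a graph $G=(V,E)$, the largest number of pairwise nonadjacent vertices. The standard example is the graph $G_{n,\theta}$ on the sphere $S^{n-1}$ in which two distinct points are adjacent when their angle is less than~$\theta$. Its stable sets are the spherical codes of angle $\theta$, and $\alpha(G_{n,\pi/3})$ is the kissing number~$\tau_n$.

This is a \emph{compact topological packing graph} in the sense of de Laat and Vallentin~\cite{LV}: its vertex set is compact, and every finite clique lies in an open clique. We always take $V$ to be metrizable, and we allow finite graphs. Dobre, D\"ur, Frerick, and Vallentin~\cite{DDFV} proved that the stability number of such a graph is the value of a linear program over the cone of copositive kernels. To obtain bounds from their formulation, one replaces this cone by a tractable subcone. Positive definite kernels give the linear programming bound~\cite{DGS}, and stronger semidefinite relaxations have been very successful in small dimensions~\cite{BV,LLM}.

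A central question is whether such relaxations can also determine the growth of~$\tau_n$. We know that
\[
2^{(0.2075\ldots+o(1))n}\le\tau_n\le 2^{(0.396\ldots+o(1))n}.
\]
The upper estimate is a recent improvement~\cite{OpenAI} of the Kabatiansky--Levenshtein bound. The lower estimate is the \emph{volume bound} $\alpha(G_{n,\theta})\ge(\sin\theta)^{-n+o(n)}$ of Chabauty, Shannon, and Wyner, which has been improved only by polynomial factors; see~\cite{CJMS}. Its counterparts are Minkowski's bound for sphere packings and the Gilbert--Varshamov bound for binary codes. We show that, for all three problems, no subexponential level of the semidefinite hierarchies below can prove that the volume bound has the correct exponent.

\medskip

We consider two hierarchies, indexed by an integer $t\ge1$. Let $I_t$ be the space of stable sets with at most $t$ elements, topologized as in~\cite{LV}, and let $I_{=1}$ be the set of singletons. The \emph{Lasserre bound} $\las_t(G)$ is the supremum of $\lambda(I_{=1})$ over all nonnegative Radon measures $\lambda$ on $I_{2t}$ such that $\lambda(\{\emptyset\})=1$ and
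\begin{equation}\label{eq:las}
\int_{I_{2t}}\ \sum_{\substack{J,J'\in I_t\\ J\cup J'=S}}K(J,J')\,d\lambda(S)\ge0
\end{equation}
for every continuous positive definite kernel $K$ on $I_t$. These bounds decrease with $t$ and reach $\alpha(G)$ by level $\alpha(G)$ \cite{LV}. For $G_{n,\theta}$ the first level is the linear programming bound. For a finite graph, $\las_t$ is the usual sum-of-squares relaxation of degree $2t$, strengthened by nonnegativity constraints.

The second hierarchy approximates the program of~\cite{DDFV} directly, as Parrilo~\cite{Parrilo} and de Klerk and Pasechnik~\cite{KP} did for finite graphs; see~\cite{KV} for related cones of kernels. Let $\mathcal{COP}^{(t)}_V$ consist of the continuous symmetric kernels $K$ on $V$ for which
\begin{equation}\label{eq:parrilo}
\Big(\sum_{u\in W}X_u^2\Big)^t\sum_{u,v\in W}K(u,v)X_u^2X_v^2
\end{equation}
is a sum of squares of polynomials for every finite $W\subseteq V$. These kernels are copositive by \cite[Lemma 2.1]{DDFV}. Put
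\[
\begin{array}{rll}
\cop_t(G)=\inf & \gamma\\
& \gamma\in\R,\ K\in\mathcal{COP}^{(t)}_V,\\
& K(x,x)=\gamma-1 & \text{for all $x\in V$,}\\
& K(x,y)\le-1 & \text{for all distinct nonadjacent $x,y$.}
\end{array}
\]
We write
\[
b_t(G)=\min\{\las_t(G),\cop_t(G)\}\ge\alpha(G)
\]
for the better of the two bounds.

\begin{theorem}\label{th:kissing}
For every $\theta\in(0,\pi/2)$ there is a $c>0$ such that, for all large~$n$,
\[
b_t(G_{n,\theta})\ge 2^{cn}(\sin\theta)^{-n}\qquad\text{for all } t\le 2^{cn}.
\]
For the kissing number, $b_t(G_{n,\pi/3})\ge2^{0.21n}$ for all $t\le2^{0.001n}$ and all large~$n$.
\end{theorem}

Thus either kissing numbers exceed all known constructions by an exponential factor in infinitely many dimensions, or the hierarchies need exponentially many levels to find even their exponent. The theorem does not decide between these alternatives, and it does not exclude improvements of the present upper bound.

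Very little geometry enters the proof. Write $\Gamma(x)$ for the set of neighbors of~$x$.

\begin{definition}\label{def:thin}
Let $p,\kappa\in(0,1]$. A compact topological packing graph is \emph{$(p,\kappa)$-thin} if $V$ carries a Borel probability measure $\omega$ and a reflexive, symmetric Borel relation, called \emph{closeness}, such that for all $x,y\in V$:
\begin{enumerate}
\item[(i)] $\omega(\Gamma(x))\le p$;
\item[(ii)] the set of points close to $x$ has measure at most $\kappa p$;
\item[(iii)] $\omega(\Gamma(x)\cap\Gamma(y))\le\kappa p$ unless $x$ and $y$ are close.
\end{enumerate}
\end{definition}

For such a graph the volume argument gives a stable set of size about $1/p$. Our main theorem says that the hierarchies exceed this by a power of~$1/\kappa$.

\begin{theorem}\label{th:main}
If $G$ is $(p,\kappa)$-thin and $700\,t\le\kappa^{-1/45}$, then
\[
b_t(G)\ge\frac{\kappa^{-1/20}}{200\,p}.
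\]
\end{theorem}

For random graphs the stability number is known, and there the method gives an unconditional gap of the optimal order.

\begin{theorem}\label{th:random}
Let $d=d(N)\ge1$ satisfy $d^7=o(N)$. With probability tending to one as $N\to\infty$, the Erd\H{o}s--R\'enyi graph $G=G(N,d/N)$ satisfies
\[
b_t(G)\ge\frac{N}{9\sqrt d}\qquad\text{for all } t\le\frac{N}{3\cdot10^6\,d^7}.
\]
\end{theorem}

For large $d$ the stability number of this graph is about $2N(\ln d)/d$ \cite{Frieze}, while $\las_1(G)\le\vartheta(G)=O(N/\sqrt d)$ \cite{CO}, where $\vartheta$ is the Lov\'asz theta number. So for fixed large $d$, a linear number of levels improves on $\vartheta$ by at most an absolute constant factor.

\medskip

Earlier barriers for geometric packing problems concern the first level. Samorodnitsky \cite{Sam1,Sam2} showed that the linear programming bounds for binary and spherical codes are exponentially larger than the volume bounds, and Torquato and Stillinger~\cite{TS} found an analogous obstruction for sphere packing. The exact exponents of these linear programs were determined recently, in~\cite{OpenAI} for sphere packing and by Salmon~\cite{Salmon} for codes. We know of no earlier result of this kind for all fixed levels of the Lasserre hierarchy, or for levels growing with~$n$.

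For sparse random graphs, Jones, Potechin, Rajendran, Tulsiani, and Xu~\cite{JPRTX} proved a lower bound of order $N/(t^{O(1)}\sqrt d\log N)$ when $(\log N)^2\le d\le\sqrt N$. Kothari, Potechin, and Xu~\cite{KPX} obtained the order $N/(t^4\sqrt d)$ for fixed $t$ and large fixed~$d$. Both papers use pseudo-calibration and norm bounds for graph matrices, and both bounds deteriorate with the level. Theorem~\ref{th:random} has no such loss, although it covers a smaller range of large degrees than~\cite{JPRTX}.

Our proof takes a different route. We attach a homogeneous linear system over a finite field to a given sparse graph, in such a way that its local solutions encode large stable sets. We then use the method of Grigoriev~\cite{Grigoriev} and Schoenebeck~\cite{Schoenebeck}, extended to prime fields by Tulsiani~\cite{Tulsiani}, which turns an expanding linear system into a feasible solution of the Lasserre hierarchy. The role of pairwise independence in such constructions is known from \cite{BGMT,Chan,KMOW}. The new ingredient is the linear system. Passing to a random sample of a packing graph and controlling its degrees and codegrees is an idea that we take from~\cite{CJMS}.

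\medskip

Section~\ref{sec:moments} reduces both hierarchies to moment sequences on finite subgraphs. In Section~\ref{sec:sparse} we construct such sequences for sparse graphs and deduce Theorem~\ref{th:random}. Section~\ref{sec:sampling} finds sparse subgraphs in thin graphs and proves Theorem~\ref{th:main}. Section~\ref{sec:kissing} treats the kissing number, sphere packings and binary codes, and Section~\ref{sec:future} lists some open questions.

\section{Moment sequences and the two hierarchies}\label{sec:moments}

\begin{definition}
Let $H$ be a finite graph with vertex set $W$. A \emph{moment sequence of order $t$} for $H$ is a family of numbers $y_S\ge0$, indexed by the sets $S\subseteq W$ with $|S|\le2t$, such that $y_\emptyset=1$, such that $y_S=0$ whenever $S$ contains an edge, and such that the matrix
\[
(y_{J\cup J'})_{J,J'\subseteq W,\ |J|,|J'|\le t}
\]
is positive semidefinite. Its \emph{value} is $\sum_{u\in W}y_{\{u\}}$.
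\end{definition}

One such sequence bounds both hierarchies from below. For finite graphs, the comparison between the two hierarchies goes back to Gvozdenovi\'c and Laurent~\cite{GL}.

\begin{proposition}\label{prop:transfer}
If a finite induced subgraph of $G$ has a moment sequence of order $t+2$ with value $\mu>0$, then $b_t(G)\ge\mu$.
\end{proposition}

\begin{proof}
Let $W$ be the vertex set of the subgraph and $y$ the sequence. Put $\lambda=\sum_S y_S\delta_S$, where $S$ runs over the stable subsets of $W$ with at most $2t$ elements. The left side of \eqref{eq:las} is then $\sum_{J,J'}K(J,J')y_{J\cup J'}$, summed over the stable $J,J'\subseteq W$ with at most $t$ elements. This is the trace inner product of two positive semidefinite matrices. Hence $\lambda$ is feasible and $\las_t(G)\ge\mu$.

For the other hierarchy, define a linear functional $\Phi$ on the real polynomials of degree at most $2t+4$ in the variables $X_u$, $u\in W$, by sending each monomial to $y_S$, where $S$ is the set of variables occurring in it. Then $\Phi(g^2)\ge0$ whenever $\deg g\le t+2$. Put $T=\sum_uX_u$ and $\mu_j=\Phi(T^j)$, so that $\mu_0=1$ and $\mu_1=\mu$.

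For $0\le j\le t$ and real $a,b$ we have $\Phi(T^j(a+bT)^2)\ge0$. For even $j$ the argument of $\Phi$ is a square. For odd $j$ we may replace one factor $T$ by $\sum_uX_u^2$ without changing the value of $\Phi$, and we obtain a sum of squares. It follows that $\mu_{j+1}^2\le\mu_j\mu_{j+2}$. By induction, $\mu_0,\dots,\mu_{t+2}$ are positive and $\mu_{t+2}/\mu_{t+1}\ge\mu$.

Let $(\gamma,K)$ be feasible for $\cop_t(G)$. The numbers $\Phi(T^tX_uX_v)$ are nonnegative, and they vanish when $u$ and $v$ are adjacent. Applying $\Phi$ to \eqref{eq:parrilo} therefore gives
\[
0\le\sum_{u,v\in W}K(u,v)\,\Phi(T^tX_uX_v)\le\gamma\mu_{t+1}-\mu_{t+2}.
\]
Thus $\gamma\ge\mu$.
\end{proof}

\section{Moment sequences for sparse graphs}\label{sec:sparse}

\begin{definition}
A finite graph is \emph{$M$-sparse} if each of its subgraphs with $m$ vertices, $1\le m\le M$, has at most $\frac76m-1$ edges.
\end{definition}

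\begin{theorem}\label{th:sparse}
Let $H$ be a $224t$-sparse graph with $N$ vertices and at most $dN/2$ edges, where $d\ge1$. Then $H$ has a moment sequence of order $t$ with value at least $N/(8\sqrt d)$.
\end{theorem}

The plan is to give every vertex a color from a field with about $\sqrt d$ elements and to select vertices of color zero. With independent colors, a vertex of color zero would have about $\sqrt d$ neighbors of the same color. We prevent this by linear equations which bundle the neighbors of a vertex $u$: when $u$ has color zero, all members of a bundle have the same color. This leaves only about $\sqrt d/2$ colors that have to avoid zero, and they do so with constant probability. For large $d$ the equations far outnumber the unknowns, but in a sparse graph they have few local consequences (Lemma~\ref{le:expansion}), and only these matter at level~$t$.

\subsection{The linear system}

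Let $H=(W,F)$, and fix a prime $q$ with $\sqrt d\le q\le2\sqrt d$. Orient the edges arbitrarily. For a vertex $u$ with out-degree $d^+(u)$, divide the arcs leaving $u$ into $k_u=\lceil d^+(u)/q\rceil$ \emph{bundles} of at most $q$ arcs each. Let $j(e)$ be the number of the bundle that contains the arc $e$. Choose labels $a_e\in\F_q$ so that arcs in the same bundle have distinct labels.

To the vertex $u$ we attach the \emph{block} of variables $(z_u,w_{u,1},\dots,w_{u,k_u})$. Let $Z=\prod_{u\in W}\F_q^{1+k_u}$ be the space of all assignments. For an arc $e$ from $u$ to $v$ define the linear form
\[
\ell_e=z_v-a_ez_u-w_{u,j(e)},
\]
and for a vertex $u$ define $x_u\colon Z\to\{0,1\}$ by
\[
x_u=1\quad\Longleftrightarrow\quad z_u=0\ \text{ and }\ w_{u,j}\ne0\ \text{ for }j=1,\dots,k_u.
\]
The function $x_u$ depends only on the block of $u$. If $\ell_e=0$ and $x_u=1$ at some point of $Z$, then $z_v=w_{u,j(e)}\ne0$ there. Hence
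\begin{equation}\label{eq:edge}
x_ux_v=0\quad\text{at every point where }\ell_e=0.
\end{equation}

For a linear form $\varphi$ on $Z$, let $\supp\varphi$ be the set of vertices whose block contains a variable with nonzero coefficient in $\varphi$, and put $\|\varphi\|=|\supp\varphi|$. For $c\in\F_q^F$ write $\ell_c=\sum_ec_e\ell_e$, and let $|c|$ be the number of nonzero entries of~$c$.

\begin{lemma}\label{le:expansion}
If $H$ is $M$-sparse and $1\le|c|\le M/2$, then $|c|+36\le28\|\ell_c\|$. In particular, $\|\ell_c\|\ge2$.
\end{lemma}

\begin{proof}
Consider the arcs $e$ with $c_e\ne0$, and let $U$ be the set of their endpoints. Then $\supp\ell_c\subseteq U$. For $u\in U$, let $i_u$ and $o_u$ be the numbers of these arcs that enter and leave $u$. Clearly $3i_u+2o_u\ge2$. We claim that
\begin{equation}\label{eq:silent}
3i_u+2o_u\ge6\qquad\text{for }u\in U\setminus\supp\ell_c.
\end{equation}
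For such a vertex the coefficients of $z_u$ and of all $w_{u,j}$ in $\ell_c$ vanish. This means that
\[
\sum_{e\text{ enters }u}c_e=\sum_{e\text{ leaves }u}a_ec_e,
\qquad\text{and}\qquad
\sum_{e\in B}c_e=0\ \text{ for every bundle $B$ at $u$.}
\]
If $o_u=0$, the first equation forces $i_u\ge2$. The case $o_u=1$ contradicts the bundle equations. If $o_u=2$, the two outgoing arcs $e,e'$ must lie in one bundle and satisfy $c_{e'}=-c_e$. The right side of the first equation is then $(a_e-a_{e'})c_e\ne0$, so $i_u\ge1$. If $o_u\ge3$, there is nothing to show. This proves~\eqref{eq:silent}.

Summing over $U$ gives
\[
5|c|=\sum_{u\in U}(3i_u+2o_u)\ge6|U|-4\|\ell_c\|.
\]
Since $|U|\le2|c|\le M$, sparsity yields $|U|\ge\frac67(|c|+1)$. Therefore
\[
4\|\ell_c\|\ge\tfrac{36}7(|c|+1)-5|c|=\tfrac17(|c|+36).\qedhere
\]
\end{proof}

\subsection{The moment sequence}

\begin{proof}[Proof of Theorem~\ref{th:sparse}]
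Let
\[
\mathcal L=\{\ell_c: c\in\F_q^F,\ |c|\le56t\}.
\]
This set contains $0$ and all the forms $\ell_e$, and $\mathcal L=-\mathcal L$. Moreover,
\begin{equation}\label{eq:closure}
\varphi,\psi\in\mathcal L\ \text{ and }\ \|\varphi+\psi\|\le2t\quad\Longrightarrow\quad\varphi+\psi\in\mathcal L.
\end{equation}
Indeed, $\varphi+\psi=\ell_c$ for some $c$ with $|c|\le112t$. Either $c=0$, or Lemma~\ref{le:expansion} with $M=224t$ gives $|c|\le28\cdot2t$.

Every function $f\colon Z\to\mathbb C$ has a unique expansion $f=\sum_\varphi\widehat f(\varphi)\chi_\varphi$, where $\varphi$ runs over the linear forms on $Z$ and $\chi_\varphi=\exp(2\pi i\varphi/q)$. If $f$ depends only on the blocks of the vertices in $S$, then only forms with $\supp\varphi\subseteq S$ occur. Define
\[
\Lambda(f)=\sum_{\varphi\in\mathcal L}\widehat f(\varphi),\qquad x_S=\prod_{u\in S}x_u,\qquad y_S=\Lambda(x_S)\quad(|S|\le2t).
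\]
We verify that $y$ is a moment sequence with the required value.

\emph{Signs and zeros.} Let $|S|\le2t$. By \eqref{eq:closure}, the set $\mathcal L_S=\{\varphi\in\mathcal L:\supp\varphi\subseteq S\}$ is an additive group, and hence a vector space over $\F_q$. Let $Z_S\subseteq Z$ be the common kernel of its elements. The average of $\chi_\varphi$ over $Z_S$ is $1$ if $\varphi\in\mathcal L_S$ and $0$ otherwise. Consequently
\begin{equation}\label{eq:local}
y_S=\frac1{|Z_S|}\sum_{\zeta\in Z_S}x_S(\zeta).
\end{equation}
So $y_S\ge0$ and $y_\emptyset=1$. If $S$ contains both ends of an arc $e$, then $\ell_e\in\mathcal L_S$, and \eqref{eq:edge} gives $y_S=0$.

\emph{Positive semidefiniteness.} On the forms $\varphi$ with $\|\varphi\|\le t$, consider the relation $\varphi\sim\psi$ defined by $\varphi-\psi\in\mathcal L$. It is reflexive and symmetric, and it is transitive by~\eqref{eq:closure}. Given real numbers $r_J$ for $|J|\le t$, put $f=\sum_Jr_Jx_J$. This function is real, and only forms with $\|\varphi\|\le t$ occur in its expansion. Since $x_Jx_{J'}=x_{J\cup J'}$, we obtain
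\[
\sum_{J,J'}r_Jr_{J'}\,y_{J\cup J'}=\Lambda(f\overline f)=\sum_{\varphi\sim\psi}\widehat f(\varphi)\overline{\widehat f(\psi)}=\sum_{C}\Big|\sum_{\varphi\in C}\widehat f(\varphi)\Big|^2\ge0,
\]
where $C$ runs over the equivalence classes.

\emph{The value.} By the last assertion of Lemma~\ref{le:expansion}, $\mathcal L_{\{u\}}=\{0\}$ for every vertex~$u$. Thus \eqref{eq:local} gives $y_{\{u\}}=q^{-1}(1-1/q)^{k_u}$. The average of the numbers $k_u$ is at most $1+d/(2q)\le1+q/2$. By convexity,
\[
\sum_{u\in W}y_{\{u\}}\ge\frac Nq\Big(1-\frac1q\Big)^{1+q/2}\ge\frac N{4q}\ge\frac N{8\sqrt d},
\]
where we used $1-1/q\ge1/2$ and $(1-1/q)^q\ge1/4$.
\end{proof}

For large $d$ one can take $q=(1+o(1))\sqrt d$, and the constant $1/8$ becomes $\eu^{-1/2}-o(1)$.

\subsection{Random graphs}

\begin{proof}[Proof of Theorem~\ref{th:random}]
Put $M=N/(4000d^7)$, which tends to infinity. Call a set of $m$ vertices, $1\le m\le M$, \emph{heavy} if it spans more than $\frac76m-1$ edges. Then $m\ge3$, and the set spans at least $k=\lfloor7m/6\rfloor$ edges. We have $k\ge m$ and $k-m\ge m/6-1$. So the expected number of heavy sets of size $m$ is at most
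\begin{align*}
\binom Nm\binom{\binom m2}{k}\Big(\frac dN\Big)^k
&\le\Big(\frac{\eu N}m\Big)^m\Big(\frac{\eu dm}{2N}\Big)^k\\
&\le\frac Nm\Big(\eu^6\Big(\frac{\eu d}2\Big)^7\frac mN\Big)^{m/6}
\le N\Big(\frac{7m}{8M}\Big)^{m/6},
\end{align*}
because $\eu^{13}/2^7<3500$. By dominated convergence, the sum of these bounds over $3\le m\le M$ is $o(N)$.

Hence, with probability tending to one, there are $o(N)$ heavy sets and at most $(1+o(1))dN/2$ edges. Deleting one vertex from each heavy set leaves an $M$-sparse induced subgraph with $(1-o(1))N$ vertices and average degree at most $(1+o(1))d$. For $t$ in the stated range we have $224(t+2)\le672t\le M$. Now apply Theorem~\ref{th:sparse} with order $t+2$, followed by Proposition~\ref{prop:transfer}.
\end{proof}

\section{Sparse subgraphs of packing graphs}\label{sec:sampling}

In a random sample from a packing graph the edges are not independent, so the count just given is not available. Instead we expose the vertices of a small dense subgraph one at a time, and gain a factor $\kappa$ whenever a new vertex has two earlier neighbors. The next lemma supplies a suitable order.

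\begin{lemma}\label{le:order}
A finite graph which is not $M$-sparse contains distinct vertices $u_1,\dots,u_m$, with $3\le m\le M$, such that each of $u_2,\dots,u_m$ has a neighbor earlier in the list, and at least $m/8$ of them have at least two.
\end{lemma}

\begin{proof}
Among the nonempty subgraphs with at most $M$ vertices that violate the sparsity inequality, let $H$ be minimal under inclusion, and let $m$ be its number of vertices. Then $m\ge3$. Also $H$ is connected, since otherwise we could add up the inequalities for its components.

List the vertices of $H$ as follows. Start with any vertex. At each later step, take an unlisted vertex with at least two listed neighbors in $H$ if there is one, and otherwise take one with exactly one listed neighbor. Let $\beta_j$ be the number of neighbors of $u_j$ in $H$ among $u_1,\dots,u_{j-1}$. Since $H$ has more than $\frac76m-1$ edges,
\begin{equation}\label{eq:excess}
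\sum_{j=2}^m(\beta_j-1)>\frac m6.
\end{equation}

Consider a maximal run $i+1,\dots,i+r$ of consecutive indices $j$ with $\beta_j\ge2$. As $\beta_2=1$, we have $i\ge2$ and $\beta_i=1$. By the rule used to choose $u_i$, each vertex of the run has at most one neighbor among $u_1,\dots,u_{i-1}$. By minimality of $H$, the vertices $u_i,\dots,u_{i+r}$ span at most $\frac76(r+1)-1\le\frac43r$ edges of $H$. Therefore
\[
\sum_{j=i+1}^{i+r}(\beta_j-1)\le r+\tfrac43r-r=\tfrac43r.
\]
Summing over all runs and comparing with \eqref{eq:excess}, we find that the runs have total length greater than $m/8$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Put
\[
M=\kappa^{-1/45},\qquad D=\tfrac18\kappa^{-1/10},\qquad N=\lfloor D/p\rfloor.
\]
Since $M\ge700$, we have $D\ge1$ and $D/(2p)\le N\le D/p$. Also $M\kappa\le1$, and
\begin{equation}\label{eq:parameters}
2MD(M\kappa)^{1/8}=\tfrac14,\qquad D\kappa\le\tfrac18.
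\end{equation}

Choose points $\xi_1,\dots,\xi_N$ independently with distribution $\omega$. By Definition~\ref{def:thin}(i) and (ii), the expected number of pairs of indices with adjacent points is at most $ND/2$, and the expected number with close points is at most $ND\kappa/2\le N/16$.

Call a sequence of distinct indices $(i_1,\dots,i_m)$, with $3\le m\le M$, \emph{bad} if no two of the points $\xi_{i_1},\dots,\xi_{i_m}$ are close, each point after the first is adjacent to an earlier one, and at least $m/8$ of the points are adjacent to two earlier ones. We estimate the probability that a given sequence is bad.

There are at most $2^m$ ways to specify $\lceil m/8\rceil$ positions at which two earlier neighbors are required. Expose the points in order, and suppose that no two of those exposed so far are close. By (i), the next point is adjacent to an earlier one with conditional probability at most $Mp$. By (iii), it is adjacent to two earlier ones with conditional probability at most $M^2\kappa p$. So the sequence is bad with probability at most
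\[
2^m(Mp)^{m-1}(M\kappa)^{m/8}.
\]
There are at most $N^m$ sequences of length $m$. By \eqref{eq:parameters}, the expected number of bad sequences is therefore at most
\[
N\sum_{m\ge3}2^m(MD)^{m-1}(M\kappa)^{m/8}\le N\sum_{m\ge3}4^{-m}=\frac N{48}.
\]

By Markov's inequality, the number of adjacent pairs exceeds $ND$ with probability at most $1/2$, and the total number of close pairs and bad sequences exceeds $N/2$ with probability at most $1/6$. Fix a sample for which neither happens. Delete one index from every close pair and one from every bad sequence.

The remaining $N'\ge N/2$ points are distinct, because closeness is reflexive. The subgraph of $G$ which they induce has at most $ND\le4D\cdot N'/2$ edges. It is $M$-sparse, since otherwise Lemma~\ref{le:order} would produce a bad sequence of undeleted indices. As $224(t+2)\le700t\le M$, Theorem~\ref{th:sparse} with $d=4D$ and Proposition~\ref{prop:transfer} give
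\[
b_t(G)\ge\frac{N'}{16\sqrt D}\ge\frac{\sqrt D}{64\,p}\ge\frac{\kappa^{-1/20}}{200\,p}.\qedhere
\]
\end{proof}

\section{The kissing number and other packing problems}\label{sec:kissing}

It remains to check that the classical packing graphs are thin with an exponentially small~$\kappa$.

\subsection{Spherical codes}

Let $\omega$ be the normalized surface measure on $S^{n-1}$. For $0<s<1$, the convex hull of the cap $\{z\in S^{n-1}:x^{\sf T}z\ge s\}$ lies in the ball of radius $\sqrt{1-s^2}$ around $sx$. Since surface area is monotone on convex bodies,
\begin{equation}\label{eq:cap}
\omega(\{z:x^{\sf T}z\ge s\})\le(1-s^2)^{(n-1)/2}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{th:kissing}]
Put $s=\cos\theta$ and $p=(\sin\theta)^{n-1}$, so that (i) holds by \eqref{eq:cap}. Fix $\sigma\in(s,1)$, and call $x$ and $y$ close if $x^{\sf T}y>\sigma$. Suppose that $x$ and $y$ are not close and have a common neighbor $z$. Then $(x+y)^{\sf T}z>2s$ and $0<|x+y|^2\le2(1+\sigma)$. So $z$ lies in the cap with center $(x+y)/|x+y|$ and height $s\sqrt{2/(1+\sigma)}$, a number strictly between $s$ and~$1$. By \eqref{eq:cap}, the graph $G_{n,\theta}$ is $(p,\kappa)$-thin with
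\[
\kappa=\rho^{(n-1)/2},\qquad
\rho=\frac1{1-s^2}\max\Big\{1-\sigma^2,\ 1-\frac{2s^2}{1+\sigma}\Big\}<1.
\]
Theorem~\ref{th:main} gives the first assertion for any $c<\frac1{90}\log_2(1/\rho)$.

For $s=1/2$ take $\sigma=9/16$. Then $\rho=175/192$, so that $1/\kappa\ge2^{0.0668(n-1)}$, while $1/p\ge2^{0.2075(n-1)}$. The second assertion follows from $0.0668/45>0.001$ and $0.2075+0.0668/20>0.21$.
\end{proof}

\subsection{Sphere packings}

Let $Q_{n,L}$ be the graph on the cube $[0,L]^n$ in which distinct points are adjacent when their distance is less than~$1$, and let $v_n$ be the volume of the unit ball. A stable set gives a packing of balls of volume $2^{-n}v_n$. The Lasserre bounds for the sphere packing density are obtained from $2^{-n}v_nL^{-n}\las_t(Q_{n,L})$ by letting $L\to\infty$; see Cohn and Salmon~\cite{CS}. The densest known packings have density $2^{-n+o(n)}$.

\begin{theorem}
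For all large $n$, all $t\le2^{0.003n}$ and all $L$ with $L^n\ge v_n$,
\[
2^{-n}v_nL^{-n}\,b_t(Q_{n,L})\ge2^{-0.992n}.
\]
\end{theorem}

\begin{proof}
Let $\omega$ be the uniform measure and $p=v_nL^{-n}$. Call two points close if their distance is less than $\sqrt{4/5}$. If they are not close, the intersection of the unit balls around them lies in the ball of radius $\sqrt{1-1/5}$ around their midpoint. So $Q_{n,L}$ is $(p,\kappa)$-thin with $\kappa=(4/5)^{n/2}\le2^{-0.1609n}$. Apply Theorem~\ref{th:main}, noting that $0.1609/45>0.003$ and $0.1609/20>0.008$.
\end{proof}

\subsection{Binary codes}

Let $B_{n,\delta}$ be the graph on $\{0,1\}^n$ in which distinct words are adjacent when their Hamming distance is less than $\delta n$. Let $h$ be the binary entropy function, so that the Gilbert--Varshamov bound is $2^{(1-h(\delta))n}$.

\begin{theorem}
For every $\delta\in(0,1/2)$ there is a $c>0$ such that, for all large $n$ and all $t\le2^{cn}$,
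\[
b_t(B_{n,\delta})\ge2^{(1-h(\delta)+c)n}.
\]
\end{theorem}

\begin{proof}
Let $\omega$ be the uniform measure and $p=2^{(h(\delta)-1)n}$. Let $P_x$ be the distribution obtained by flipping each bit of $x$ independently with probability $\delta$. Every word $z$ within distance $\delta n$ of $x$ has $P_x(z)\ge2^{-h(\delta)n}$, which gives~(i).

Call two words close if their distance is less than $\delta n/2$. By the same argument, the words close to $x$ have measure at most $2^{(h(\delta/2)-h(\delta))n}p$. If $x$ and $y$ have distance $m\ge\delta n/2$, then
\[
2^{-h(\delta)n}\,|\Gamma(x)\cap\Gamma(y)|\le\sum_z\sqrt{P_x(z)P_y(z)}=\big(4\delta(1-\delta)\big)^{m/2}\le\big(4\delta(1-\delta)\big)^{\delta n/4}.
\]
Thus $B_{n,\delta}$ is $(p,\kappa)$-thin with an exponentially small $\kappa$, and Theorem~\ref{th:main} applies.
\end{proof}

\section{Future work}\label{sec:future}

We have not optimized the exponents in Theorem~\ref{th:main}. The best exponent for the kissing number that subexponential levels can reach lies between $0.21$ and $0.397$, and determining it seems to require a construction that also works in dense graphs. A good test case is $s=\cos\theta\to0$, where the volume bound has an exponent of order $s^2$ and the linear programming bound has one of order $s^2\log(1/s)$. Can some level remove the logarithm?

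For random graphs, two questions remain: whether the constant in Theorem~\ref{th:random} can be raised to that of the theta number, and which power of $d$ governs the level at which the hierarchy begins to improve on the order $N/\sqrt d$.

\end{document}
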